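\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\fg{\mathfrak g}
\def\fk{\mathfrak k}
\def\fp{\mathfrak p}
\def\fa{\mathfrak a}
\def\fn{\mathfrak n}
\def\fj{\mathfrak j}
\def\pc{\mathfrak p_{\mathbb C}}
\def\bff{\mathbf f}
\def\cA{\mathcal A}
\def\cW{\mathcal W}
\def\cJ{\mathcal J}
\def\cI{\mathcal I}
\def\bs{\backslash}
\def\inp#1#2{\langle #1,#2\rangle}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\SL{\mathrm{SL}}
\def\Sp{\mathrm{Sp}}

\title{On the growth condition for automorphic forms in higher rank}
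\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

In this paper we settle the conjecture of R.~Miatello and N.~Wallach \cite{MW} that in higher rank the growth condition in the definition of an automorphic form is redundant. We disprove it by examples on symplectic groups. We also prove that it is true for $\SL(3,\R)$, for $\SL(3,\C)$, and for every semisimple group which is not simple.

Let $G$ be a connected semisimple Lie group with finite center and no compact factors, $K$ a maximal compact subgroup, and $\Gamma$ an irreducible lattice. We write $\cW(\Gamma\bs G)$ for the space of smooth functions on $\Gamma\bs G$ which are finite under $K$ and under the center $Z(\fg)$ of the enveloping algebra. The space $\cA(\Gamma\bs G)$ of automorphic forms consists of those $f\in\cW(\Gamma\bs G)$ which have moderate growth, meaning that $|f(g)|\le C\|\Ad g\|^N$ for some $C$ and $N$. The conjecture asserts that
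\begin{equation}\label{e: MW}
\cW(\Gamma\bs G)=\cA(\Gamma\bs G)
\end{equation}
whenever the real rank of $G$ is at least two.

Before describing our results, we recall what was known. In rank one, \eqref{e: MW} fails, as the modular function $j$ shows. Further examples are the Poincar\'e series formed with growing Whittaker functions, due to D.~Niebur \cite{Ni} for $\SL(2,\R)$ and to Miatello and Wallach \cite{MW} in general. In higher rank, Koecher's principle \cite{Ko} gives moderate growth for holomorphic forms. Miatello and Wallach verified \eqref{e: MW} for groups obtained from $\mathrm{SO}(n,1)$ over number fields. For a simple group, the strongest result known to us is that of S.~Miller and T.~Trinh \cite{MT}, who treat $K$-invariant eigenfunctions for $\SL(3,\Z)$ with generic eigenvalue. They exclude non-decaying Whittaker functions under an a priori exponential bound, and they obtain moderate growth under additional hypotheses such as absolute convergence of the Fourier expansion.

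We shall show that \eqref{e: MW} fails for the Siegel modular group $\Sp(2n,\Z)$, for every $n\ge2$. For a lattice in $\Sp(2n,\C)$ it fails even for $K$-invariant joint eigenfunctions. See Theorem \ref{t: counter}.

In the other direction, we shall show that \eqref{e: MW} holds for every irreducible lattice, provided that
\begin{equation}\label{e: hyp}
\fg\ \text{is not simple, or}\ \fg=\mathfrak{sl}(3,\R),\ \text{or}\ \fg=\mathfrak{sl}(3,\C).
\end{equation}
See Theorem \ref{t: main}. No assumption is made on the $K$-types, the infinitesimal character or the rate of growth. The theorem covers $\SL(3)$ over every number field, and every simple algebraic group over a number field with at least two archimedean places. We do not decide \eqref{e: MW} for the remaining lattices in simple groups; in particular the case of $\SL(n,\Z)$, $n\ge4$, is left open.

Our use of jets has a parallel in the work of E.~P.~van den Ban and S.~Souaifi \cite{BS}. They compare two Paley--Wiener spaces by writing all conditions as linear relations between finite jets, and by showing that on finitely many $K$-types these relations are governed by the Hecke algebra of $(G,K)$. In Section \ref{s: notation} below the Hecke algebra supplies linear relations between the jets of an element of $\cW(\Gamma\bs G)$, and these relations are the same at every point.

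Relations between finite jets pass to limits. In Section \ref{s: limits} we rescale the function near complex points at which it increases rapidly in a direction $\zeta$. The limit satisfies equations whose symbols are limits of jets, taken near $\zeta$, of invariant polynomials. Under \eqref{e: hyp}, these equations are incompatible with the curvature of a horosphere. The rescaling is that of Pinchuk's method \cite{Pi}, and the passage to model equations follows H\"ormander \cite{Ho}.

In Section \ref{s: height} we exhaust $\Gamma\bs G$ by compact sets whose boundaries are close to horospheres. This is a smoothed version of an exhaustion of the kind constructed by Leuzinger \cite{Le}. Section \ref{s: growth} combines the two ingredients by a maximum modulus argument. It is modelled on Wiman--Valiron theory and on the use of pseudoconcavity by Andreotti and Grauert \cite{AG}.

The final Section \ref{s: symplectic} is independent of the others and contains the counterexamples. They are Poincar\'e series in which the Whittaker function is replaced by a Fourier--Jacobi coefficient times a growing radial factor. For $\Sp(4,\R)$, radial equations of this type were studied by Hirano \cite{Hi}.

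\section{Notation and preliminaries}\label{s: notation}

Let $G$, $K$ and $\Gamma$ be as in the introduction, and let $\fg=\fk\oplus\fp$ be the Cartan decomposition. We fix a positive multiple $\inp\cdot\cdot$ of the Killing form and extend it complex bilinearly. Orthogonality always refers to this bilinear form. Together with the Cartan involution it determines a Hermitian norm $|\cdot|$ on $\fg_\C$. For a polynomial $P$ on $\pc$, the operator $P(\partial)$ is defined by $P(\partial)e^{\inp\zeta\cdot}=P(\zeta)e^{\inp\zeta\cdot}$. For $c>0$ we denote by $\fp(c)$ the compact set of $\xi\in\fp$ whose component in each simple ideal of $\fg$ has norm between $c$ and $c^{-1}$.

The algebra $U(\fg)$ acts on functions by right differentiation. Fix a non-zero $f\in\cW(\Gamma\bs G)$. The $(\fg,K)$-module $V$ generated by $f$ is finitely generated and $Z(\fg)$-finite, hence admissible; see \cite[\S3.4]{Wa}. Let $V_\vartheta$ be a finite sum of isotypic components containing $f$, and define
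$$
\bff:\Gamma\bs G\to V_\vartheta^*,\qquad \bff(g)(v)=v(g).
$$
Then $\bff(gk)=\tau(k)^{-1}\bff(g)$, where $\tau$ is the representation of $K$ in $V_\vartheta^*$. We fix a norm on this finite dimensional space.

\begin{lemma}\label{l: hecke}
For each $K$-invariant polynomial $P$ on $\pc$ there exists $A_P\in\operatorname{End}(V_\vartheta^*)$ such that, for all $g\in G$,
\begin{equation}\label{e: hecke}
P(\partial_Y)\,\bff(g\exp Y)\big|_{Y=0}=A_P\,\bff(g).
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side is $D\bff(g)$, where $D\in U(\fg)^K$ is the symmetrization of $P$. The product of $D$ with the projection onto $V_\vartheta$ is an element of the Hecke algebra which preserves $V_\vartheta$. Take for $A_P$ the transpose of its action.
\end{proof}

\begin{lemma}\label{l: extension}
There exist a compact neighborhood $U$ of $e$ in $G$, a ball about $0$ in $\fg_\C$ and a constant $C_0$ with the following property. For every $g\in G$, the function $X\mapsto\bff(g\exp X)$ extends holomorphically to the ball and is bounded there by $C_0\sup_{gU}|\bff|$.
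\end{lemma}

\begin{proof}
Let $\Delta\in U(\fg)^K$ be the sum of the squares of an orthonormal basis of $\fg$. As above, $\Delta\bff=A\bff$ for a constant matrix $A$, and all left translates of $\bff$ satisfy this elliptic equation. Fix any $U$. The bounded solutions on its interior form a Banach space of analytic functions. In exponential coordinates, this space is the union over $n$ of the closed, convex and balanced sets defined by $|\partial^\alpha u(0)|\le n^{|\alpha|+1}\alpha!$ for all $\alpha$. By Baire's theorem one of these sets is a neighborhood of zero.
\end{proof}

We may therefore evaluate $\bff$ at products $g\exp X_1\cdots\exp X_l$ with small $X_j\in\fg_\C$, multiplying by the Campbell--Hausdorff formula. By analytic continuation, \eqref{e: hecke} remains valid at such points, and so does the transformation rule under $\exp X$ for small $X\in\fk_\C$. We fix $r>0$ so small that all products below make sense for $v\in\fp$ with $|v|\le r$.

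\section{Jet relations and their limits}\label{s: limits}

\subsection{The rescaling process}

\begin{definition}\label{d: peak}
Let $\zeta\in\pc\setminus\{0\}$ and let $q$ be a real quadratic form on the real vector space underlying $\pc$. A \emph{peak of type} $(\zeta,q)$ consists of the following data, indexed by $k\in\mathbb N$:
\begin{enumerate}
\item[(a)] points $z_k=g_k\exp(iv_k)$ with $g_k\in G$, $v_k\in\fp$, $|v_k|\le r$ and $\bff(z_k)\ne0$;
\item[(b)] positive numbers $\rho_k\to0$;
\item[(c)] real functions $\phi_k$ on a fixed neighborhood of $0$ in $\pc$ such that, uniformly in $k$,
$$
\phi_k(Y)=\Re\inp{\zeta_k}Y+q_k(Y)+O(|Y|^3),
$$
with vectors $\zeta_k\to\zeta$ and quadratic forms $q_k\to q$.
\end{enumerate}
It is required that on this neighborhood
\begin{equation}\label{e: peak}
(\rho_k^2-\phi_k(Y))\,|\bff(z_k\exp Y)|\le2\rho_k^2\,|\bff(z_k)|.
\end{equation}
\end{definition}

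We fix a peak, and pass to subsequences without comment. Put $\nu_k=\bar\zeta_k/|\zeta_k|^2$ and $p_ky=y-\inp{\zeta_k}y\nu_k$. The maps $p_k$ converge to a projection $p$ onto $\zeta^\perp$. For $(s,y)\in\C\times\pc$ we define
$$
Y_k(s,y)=\rho_k^2s\,\nu_k+\rho_k\,p_ky,\qquad
w_k(s,y)=\frac{\bff(z_k\exp Y_k(s,y))}{|\bff(z_k)|}.
$$
Note that
\begin{equation}\label{e: inverse}
Y=Y_k\big(\rho_k^{-2}\inp{\zeta_k}Y,\ \rho_k^{-1}Y\big),\qquad Y\in\pc .
\end{equation}
The functions $\rho_k^{-2}\phi_k(Y_k(s,y))$ converge locally uniformly to $\Re s+q(py)$. By \eqref{e: peak} and Montel's theorem, we may assume that $w_k$ converges locally uniformly on
$$
\mathcal D=\{(s,y)\mid \Re s+q(py)<1\}
$$
to a holomorphic function $w$ with
\begin{equation}\label{e: bound}
|w(0,0)|=1,\qquad |w(s,y)|\le2\,(1-\Re s-q(py))^{-1}.
\end{equation}

\subsection{The ideal of relations}

If $Q$ is a polynomial on $\pc$ with homogeneous components $Q_j$, and $m\ge\deg Q$, we put
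$$
Q^{[m]}=\sum_j\partial_s^{\,m-j}Q_j(\partial_y).
$$
The polynomials $Q$ such that $Q^{[m]}w=0$ for some $m$ form an ideal, denoted $\cJ$. For a polynomial $P$ we define its rescaled jet at $\zeta_k$ by
$$
J_kP(y)=P(\zeta_k+\rho_ky).
$$
Below, $\|\cdot\|$ is any norm on the polynomials of the relevant bounded degree.

\begin{prop}\label{p: limit}
Let $P_1,\dots,P_l$ be homogeneous $K$-invariant polynomials of positive degree. Let $a_{kj}\in\C$ be such that
$$
\sum_ja_{kj}J_kP_j\to Q,\qquad\text{and}\qquad \rho_k\|a_{kj}J_kP_j\|\to0\quad\text{for each }j.
$$
Then $Q\in\cJ$.
\end{prop}

\begin{proof}
Let $P\neq 0$ be invariant and homogeneous of degree $m>0$. It suffices to show that
\begin{equation}\label{e: error}
(J_kP)^{[m]}w_k=O(\rho_k\|J_kP\|)
\end{equation}
locally uniformly on $\mathcal D$. Indeed, Cauchy's estimates then give the same bound for every larger $m$, and we may form the linear combination and pass to the limit.

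Let $(s_0,y_0)$ range over a compact subset of $\mathcal D$, put $Y_0=Y_k(s_0,y_0)$, and define
$$
\tilde w_k(s,y)=\bff\big(z_k\exp Y_0\exp Y_k(s,y)\big)/|\bff(z_k)|
$$
on a small fixed ball about the origin. We have $(J_kP)^{[m]}=P(\zeta_k\partial_s+\rho_k\partial_y)$. In view of \eqref{e: inverse}, relation \eqref{e: hecke} at the point $z_k\exp Y_0$ therefore reads
\begin{equation}\label{e: exact}
(J_kP)^{[m]}\tilde w_k(0,0)=\rho_k^{2m}A_P\,\tilde w_k(0,0).
\end{equation}
Both $Y_0$ and $Y=Y_k(s,y)$ are $O(\rho_k)$. Since $[\fp,\fp]\subset\fk$,
$$
\exp Y_0\exp Y=\exp(Y_0+Y+Y')\exp X,
$$
with $Y'\in\pc$ of order $O(\rho_k^3)$ and $X\in\fk_\C$ of order $O(\rho_k^2)$. By \eqref{e: inverse}, $Y'=Y_k(s',y')$ with $(s',y')=O(\rho_k)$. Hence
$$
\tilde w_k(s,y)=w_k(s_0+s,y_0+y)+O(\rho_k)
$$
on the ball. By Cauchy's estimates, the $m$-jet of $\tilde w_k$ at the origin and that of $w_k$ at $(s_0,y_0)$ differ by $O(\rho_k)$. Finally, the leading term of $J_kP$ shows that $\rho_k^m=O(\|J_kP\|)$. Thus \eqref{e: exact} implies \eqref{e: error}.
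\end{proof}

\begin{lemma}\label{l: forbidden}
The ideal $\cJ$ contains no polynomial of either of the following kinds.
\begin{enumerate}
\item[(a)] A non-zero polynomial which factors through the orthogonal projection onto $F_\C$, where $F\subset\fp\cap\zeta^\perp$ is a real subspace on which $q$ is negative definite.
\item[(b)] A polynomial $\inp\omega\cdot+b$, where $b\in\C$, the vector $\omega$ is orthogonal to $\omega$, $\zeta$ and $\bar\zeta$, and $q(\Re\omega)+q(\Im\omega)<0$.
\end{enumerate}
In particular, $1\notin\cJ$.
\end{lemma}

\begin{proof}
The forms $q$ and $q\circ p$ agree on $\zeta^\perp$. In view of \eqref{e: bound}, the result follows from Lemma \ref{l: vanishing} of the appendix. The last assertion is the case $F=0$.
\end{proof}

\begin{cor}\label{c: nilpotent}
The element $\zeta$ is nilpotent. In particular $\inp\zeta\zeta=0$, so that $\Re\zeta$ and $\Im\zeta$ are orthogonal and of equal length.
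\end{cor}

\begin{proof}
If $P$ is a homogeneous invariant of positive degree, then $J_kP\to P(\zeta)$. Hence $P(\zeta)\in\cJ$, and so $P(\zeta)=0$. Apply this to $P(Y)=\tr(\ad Y)^m$, $m\geq 1$.
\end{proof}

The goal of this section is the following result.

\begin{prop}\label{p: no peak}
Assume \eqref{e: hyp}. For every $c>0$ there exists $\varepsilon>0$ such that there is no peak of a type $(\zeta,q)$ satisfying
\begin{equation}\label{e: concave}
\xi:=\Re\zeta\in\fp(c),\qquad q(y)\le-c\,|[\xi,y]|^2+\varepsilon|y|^2\quad(y\in\fp).
\end{equation}
\end{prop}

The proof occupies the next two subsections, where we assume that such a peak is given. We will use that \eqref{e: concave} implies
\begin{equation}\label{e: trace}
q(\Re\omega)+q(\Im\omega)\le-c\,|[\xi,\omega]|^2+\varepsilon|\omega|^2,\qquad\omega\in\pc.
\end{equation}

\subsection{The case of a product}

Let $\fg=\fg^1\oplus\fg^2$ be a decomposition into non-zero ideals. We indicate components by superscripts. Each $\zeta^j$ is non-zero and nilpotent. For the invariant $P(Y)=\inp{Y^j}{Y^j}$ we have
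$$
J_kP(y)=P(\zeta_k)+2\rho_k\inp{\zeta_k^j}y+O(\rho_k^2).
$$
A limit of $J_kP/\|J_kP\|$ belongs to $\cJ$ and hence is not constant. Thus $\inp{\zeta^j}\cdot+b_j\in\cJ$ for some $b_j\in\C$. Consequently $\cJ$ contains a polynomial $\inp\omega\cdot+b$ with
$$
\omega=|\xi^1|^{-2}\zeta^1-|\xi^2|^{-2}\zeta^2 .
$$
Since $\inp{\zeta^j}{\zeta^j}=0$ and $\inp{\zeta^j}{\bar\zeta^j}=2|\xi^j|^2$, this vector is orthogonal to $\omega$, $\zeta$ and $\bar\zeta$.

If $[\xi^1,\zeta^1]$ were zero, the real and imaginary parts of $\zeta^1$ would commute, and $\zeta^1$ would be semisimple. Hence $[\xi,\omega]\ne0$. The nilpotent elements with real part in $\fp(c)$ form a compact set, so $|[\xi,\omega]|/|\omega|$ has a positive lower bound depending only on $c$. For small $\varepsilon$ the right-hand side of \eqref{e: trace} is negative. This contradicts Lemma \ref{l: forbidden}(b).

\subsection{The case of $\SL(3)$}

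Now $\fp$ consists of the real symmetric, or of the Hermitian, $3\times3$ matrices of trace zero. We realize $\pc$ in $\mathfrak{sl}(3,\C)$, so that $\bar Y$ is the adjoint matrix $Y^*$, and we take $\inp XY=\tr XY$. Put $P_2(Y)=\frac12\tr Y^2$ and $P_3(Y)=\frac13\tr Y^3$.

As in the previous subsection, a limit of $J_kP_2/\|J_kP_2\|$ is not constant, so that $P_2(\zeta_k)=O(\rho_k)$. Since $dP_2(\zeta)\ne0$, we may write $\zeta_k=\eta_k+\rho_ke_k$, with $P_2(\eta_k)=0$ and $e_k\to e$. Put
$$
J'_kP(y)=P(\eta_k+\rho_ky),\qquad \cJ'=\{Q\mid Q(\cdot+e)\in\cJ\}.
$$
Proposition \ref{p: limit} and Lemma \ref{l: forbidden} remain valid for $J'_k$ and $\cJ'$. In particular,
\begin{equation}\label{e: linear}
\inp\zeta\cdot=\lim\rho_k^{-1}J_k'P_2\in\cJ'.
\end{equation}

Put $d_k=P_3(\eta_k)$; then $\eta_k^3=d_kI$ by the Cayley--Hamilton theorem. Choose $c_k\in\C$ such that $\omega_k=\eta_k^2-c_k\eta_k$ is orthogonal to $\eta_k^*$. Then
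\begin{equation}\label{e: identities}
[\omega_k,\eta_k]=0,\qquad\inp{\omega_k}{\eta_k}=3d_k,\qquad\inp{\omega_k}{\omega_k}=-6c_kd_k,
\end{equation}
and
\begin{equation}\label{e: cubic}
(J_k'P_3-c_kJ_k'P_2)(y)=d_k+\rho_k\inp{\omega_k}y+\rho_k^2\tr(\eta_ky^2)+O(|c_k|\rho_k^2+\rho_k^3).
\end{equation}
Let $t_k=|\omega_k|+\rho_k$. If $\zeta^2=0$, then $c_k\to0$. Otherwise $\zeta^2\notin\C\zeta$, so that $t_k$ is bounded below. In both cases,
\begin{equation}\label{e: small}
c_k\rho_k/t_k\to0 .
\end{equation}
Since $\|J_k'P_2\|=O(\rho_k)$, it follows that Proposition \ref{p: limit} applies to \eqref{e: cubic} divided by $|d_k|+\rho_kt_k$. The limit cannot be a non-zero constant, hence $d_k=O(\rho_kt_k)$. Dividing by $\rho_kt_k$ instead, we obtain
\begin{equation}\label{e: Q}
Q(y)=b+\inp\omega y+a\tr(\zeta y^2)\ \in\cJ',
\end{equation}
where $\omega=\lim\omega_k/t_k$ and $a=\lim\rho_k/t_k$. Thus $|\omega|+a=1$. By \eqref{e: identities} and \eqref{e: small},
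\begin{equation}\label{e: omega}
[\omega,\zeta]=0,\qquad\inp\omega\zeta=\inp\omega{\zeta^*}=\inp\omega\omega=0 .
\end{equation}

First assume that $a=0$. We claim that $[\xi,\omega]\ne0$ for every unit vector $\omega$ satisfying \eqref{e: omega}. If not, $\omega$ commutes with $\zeta$ and $\zeta^*$. These generate a non-commutative self-adjoint algebra, under which $\C^3$ is either irreducible or the sum of irreducible modules of dimensions $2$ and $1$. By Schur's lemma $\omega$ is diagonalizable, with eigenvalues $\mu,\mu,-2\mu$. Then $\inp\omega\omega=0$ forces $\omega=0$, which proves the claim. By compactness, $|[\xi,\omega]|$ has a positive lower bound depending only on $c$. For small $\varepsilon$, \eqref{e: trace} and \eqref{e: Q} contradict Lemma \ref{l: forbidden}(b).

Next assume that $a>0$. Then $\omega_k\to0$, so $\zeta^2\in\C\zeta$, and hence $\zeta^2=0$. In a suitable orthonormal basis $u_1,u_2,u_3$ of $\C^3$ we have $\zeta=\lambda E_{13}$ with $\lambda>0$. In the real case $\zeta$ is symmetric of rank one, and we take $u_3=\bar u_1$ and $u_2$ real. Let $F$ be the space of $y\in\fp$ whose entries in this basis vanish, except for $y_{12},y_{21},y_{23},y_{32}$. Then $F\perp\zeta$, and the projection onto $F_\C$ retains just these four entries.

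A matrix commuting with $E_{13}$ is upper triangular, with equal first and last diagonal entries. Hence \eqref{e: omega} implies $\omega\in\C E_{12}+\C E_{23}$, and so $\omega\in F_\C$. Moreover,
$$
\inp\zeta y=\lambda y_{31},\qquad\tr(\zeta y^2)=\lambda y_{31}(y_{11}+y_{33})+\lambda y_{32}y_{21}.
$$
By \eqref{e: linear} and \eqref{e: Q}, the ideal $\cJ'$ contains
$$
b+\inp\omega y+a\lambda\,y_{32}y_{21}.
$$
This polynomial factors through $F_\C$. Its quadratic part is non-zero; in the real case it equals $a\lambda(u_1^tyu_2)^2$. Finally, $\xi=\frac\lambda2(E_{13}+E_{31})$, so that $|[\xi,y]|^2=\frac12|\xi|^2|y|^2$ for $y\in F$. If $\varepsilon<c^3/2$, then $q$ is negative definite on $F$. This contradicts Lemma \ref{l: forbidden}(a), and Proposition \ref{p: no peak} is proved.\qed

\section{A height function}\label{s: height}

In this section $G$ has real rank at least two and $\Gamma$ is not cocompact.

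\begin{prop}\label{p: height}
There exist $c>0$ and a $\Gamma$-invariant Lipschitz function $h$ on $G/K$, whose sublevel sets are compact modulo $\Gamma$, such that the following holds whenever $h(g)$ is large enough.
\begin{enumerate}
\item[(a)] The function $Y\mapsto h(g\exp Y)$ is smooth on the unit ball of $\fp$, and its derivatives of orders $1,2,3$ are bounded independently of $g$.
\item[(b)] Its Taylor polynomial $h(g)+\inp{\xi_g}Y+q_g(Y)$ of degree two satisfies
$$
\xi_g\in\fp(c),\qquad q_g(Y)\le-c\,|[\xi_g,Y]|^2+O(h(g)^{-1})|Y|^2 .
$$
\end{enumerate}
\end{prop}

We prepare for the proof with two lemmas. By Margulis' arithmeticity theorem \cite[Ch.~IX]{Ma}, the adjoint group $\mathbf G$ of $\fg$ has a $\Q$-structure for which it is $\Q$-simple and $\Ad\Gamma$ is an arithmetic subgroup. Fix a minimal rational parabolic subgroup $P_0$ and a maximal $\Q$-split torus in it, with Lie algebra $\fa_0$ and simple roots $\alpha_1,\dots,\alpha_l$. The proposition does not depend on the choice of base point in $G/K$, so we may assume that $\fa_0\subset\fp$. By reduction theory \cite[\S\S12, 15]{Bo}, every point of $G/K$ is represented by an element
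\begin{equation}\label{e: siegel}
g=\gamma\,\sigma\,x\exp H .
\end{equation}
Here $\gamma\in\Gamma$, $\sigma$ lies in a fixed finite subset of $\mathbf G(\Q)$, $x\in P_0$, and $H\in\fa_0$. The numbers $\alpha_i(H)$ are bounded below, and $\exp(-H)\,x\exp H$ lies in a fixed compact set.

Let $\fn_i$ be the nilradical of the standard maximal rational parabolic subalgebra attached to $\alpha_i$. Its top exterior power is a line $\ell_i$ in the exterior algebra of $\fg$, which generates a rational $\mathbf G$-module $V_i$. The $\fa_0$-weight $\mu_i$ of $\ell_i$ is a positive multiple of the $i$-th fundamental weight. The weights of $V_i/\ell_i$ have the form $\mu_i-\alpha_i-\sum n_j\alpha_j$ with $n_j\ge0$. We choose a $\Gamma$-stable lattice $\Lambda_i\subset V_i(\Q)$, and a $K$-invariant inner product on $V_i(\R)$ for which $\fp$ acts symmetrically. Fix a regular dominant $H_0\in\fa_0$ and put
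$$
\varpi_i=\frac{\mu_i}{\mu_i(H_0)},\qquad
h_i(g')=-\frac1{\mu_i(H_0)}\log\min_{v\in\Lambda_i\setminus\{0\}}\|g'^{-1}v\|.
$$
The functions $h_i$ on $G/K$ are $\Gamma$-invariant and Lipschitz. Given \eqref{e: siegel}, let $v_i$ generate $\Lambda_i\cap\gamma\sigma\ell_i$, and put $b_i(g')=-\mu_i(H_0)^{-1}\log\|g'^{-1}v_i\|$.

\begin{lemma}\label{l: reduction}
On the unit ball about $gK$, both $h_i$ and $b_i$ equal $\varpi_i(H)+O(1)$. There exists $\delta\in(0,1)$ such that, if $|H|$ is large, then for each $i$ either $h_i=b_i$ on this ball, or $\varpi_i(H)\le(1-\delta)\max_j\varpi_j(H)$.
\end{lemma}

\begin{proof}
For $g'K$ in the ball, $\|g'^{-1}v\|$ is comparable to $\|\exp(-H)\sigma^{-1}\gamma^{-1}v\|$. For $v=v_i$ this is comparable to $e^{-\mu_i(H)}$. If $v\in\Lambda_i\setminus\Z v_i$, then $\sigma^{-1}\gamma^{-1}v$ has a non-zero component of lower weight. That component lies in a fixed lattice, so the norm is at least a constant times $e^{\alpha_i(H)-\mu_i(H)}$. This proves the first assertion, and shows that $h_i=b_i$ unless $\alpha_i(H)$ is bounded by a fixed constant.

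By compactness it now suffices to check that $\varpi_i(H)<\max_j\varpi_j(H)$ for every dominant $H\ne0$ with $\alpha_i(H)=0$. Suppose that $\varpi_i(H)=\max_j\varpi_j(H)=1$. Then $H_0-H$ is a non-negative combination of the coroots $\alpha_j^\vee$ with $j\ne i$. Hence $\alpha_i(H)\ge\alpha_i(H_0)>0$.
\end{proof}

The lines through the vectors $g^{-1}v_i$ are stable under a common parabolic subgroup. Hence these are highest weight vectors for a common choice of a maximal abelian subspace $\fa\subset\fp$ and of positive roots. For a positive root $\beta$, let $Y_\beta$ be the component of $Y\in\fp$ in $\fg_\beta+\fg_{-\beta}$.

\begin{lemma}\label{l: busemann}
There are dominant elements $\xi_i\in\fa$ such that
$$
b_i(g\exp Y)=b_i(g)+\inp{\xi_i}Y-\tfrac12\sum_{\beta>0}\beta(\xi_i)|Y_\beta|^2+O(|Y|^3).
$$
The $K$-orbit of $\xi_i$ is independent of $g$, and $\xi_i$ has a non-zero component in every simple ideal of $\fg$.
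\end{lemma}

\begin{proof}
Let $v$ be a unit highest weight vector of weight $\mu$. Then
$$
-\log\|e^{-Y}v\|=(Yv,v)-\big(\|Yv\|^2-(Yv,v)^2\big)+O(|Y|^3).
$$
Write $Y_\beta=X_\beta+X_{-\beta}$. The term in parentheses is $\sum\|X_{-\beta}v\|^2$, and
$$
\|X_{-\beta}v\|^2=([X_\beta,X_{-\beta}]v,v)=\tfrac12\inp\beta\mu|Y_\beta|^2 .
$$
This gives the formula, with $\xi_i$ proportional to the weight of $g^{-1}v_i$. That weight is the sum of the roots in a conjugate of $\fn_i$. The Galois group permutes the simple ideals of $\fg_\C$ transitively, so the rational subalgebra $\fn_i$ meets each of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p: height}]
Let $\chi\ge0$ be smooth, of integral one, and supported where $|x-1|\le\delta/10$. For $t\in\R^l$ we put
$$
\Psi(t)=\int\max_j(x_jt_j)\prod_j\chi(x_j)\,dx .
$$
This function is Lipschitz, homogeneous of degree one, and non-decreasing in each variable. Where $\max_jt_j>0$, it does not depend on those variables which satisfy $t_i<(1-\delta/2)\max_jt_j$. Substituting $x_jt_j$ for $x_j$ in the remaining variables, we see that $\Psi$ is smooth there. Moreover, $\frac12\le\sum_i\partial_i\Psi\le2$.

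We define $h=\Psi(h_1,\dots,h_l)$. By Lemma \ref{l: reduction}, $h(g)$ is comparable to $|H|$ for large $|H|$, so the sublevel sets are compact modulo $\Gamma$. By the same lemma, $h=\Psi(b_1,\dots,b_l)$ on the unit ball about $gK$ if $h(g)$ is large. At the points concerned, the derivatives of $\Psi$ of order $m$ are $O(h(g)^{1-m})$. The derivatives of $b_i(g\exp Y)$ are bounded uniformly in $g$. This proves (a). By Lemma \ref{l: busemann},
$$
\xi_g=\sum_i(\partial_i\Psi)\,\xi_i,\qquad
q_g(Y)=-\tfrac12\sum_{\beta>0}\beta(\xi_g)|Y_\beta|^2+O(h(g)^{-1})|Y|^2 .
$$
The closed Weyl chamber of each simple ideal is a convex cone containing no line. Hence $\xi_g\in\fp(c)$ for a fixed $c$. Since $|[\xi_g,Y]|^2=\sum\beta(\xi_g)^2|Y_\beta|^2$, assertion (b) follows after decreasing $c$.
\end{proof}

\section{Moderate growth}\label{s: growth}

\subsection{The maximum modulus}

We assume \eqref{e: hyp} and retain the notation of the previous section. For a constant $R\geq1$, to be chosen below, and for $g\in G$ and $v\in\fp$ with $|v|\le r$, we put
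$$
\phi(g,v)=h(g)+R|v|^2,\qquad
M(T)=\max_{g,v}\ (T-\phi(g,v))\,|\bff(g\exp iv)|.
$$
For large $T$ the maximum is positive. It is attained, since the set where $\phi\le T$ is compact modulo $\Gamma$.

\begin{prop}\label{p: depth}
If $R$ is large enough, there exist $T_0$ and $\delta>0$ such that, for all $T\ge T_0$, we have $T-\phi\ge\delta$ at every point where $M(T)$ is attained.
\end{prop}

\begin{proof}
Suppose not. Then there are $T_k\to\infty$ and maximum points $(g_k,v_k)$ for which $\rho_k^2:=T_k-\phi(g_k,v_k)$ tends to zero. In particular $h(g_k)\to\infty$. In this proof, implied constants are independent of $R$.

Choose $L$ such that $|h(gu)-h(g)|\le L$ for $g\in G$ and $u\in U$. If $R|v_k|^2\ge L+1$, then $T_k-h\ge1$ on $g_kU$, so that $|\bff|\le M(T_k)$ there. Lemma \ref{l: extension} then gives $M(T_k)\le\rho_k^2C_0M(T_k)$, which is false for large $k$. Hence
\begin{equation}\label{e: v bound}
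R|v_k|^2\le L+1 .
\end{equation}
In particular, $|v_k|\le r/2$ if $R$ is large.

By the inverse function theorem, for small $v\in\fp$ and $Y\in\pc$ we may write
$$
\exp(iv)\exp Y=\exp(x)\exp(iv')\exp X,
$$
where $x,v'\in\fp$ and $X\in\fk_\C$ are real analytic functions of $(v,Y)$. Here $X=O(|Y|)$. Put
$$
\phi_k(Y)=\phi\big(g_k\exp x(v_k,Y),\,v'(v_k,Y)\big)-\phi(g_k,v_k).
$$
The maximality of $(g_k,v_k)$ implies \eqref{e: peak} on a fixed neighborhood of zero. By Proposition \ref{p: height}(a), the $\phi_k$ are bounded in $C^3$. For a subsequence they therefore have expansions as in Definition \ref{d: peak}(c), and $v_k\to v$. We may also assume that $\xi_{g_k}\to\xi_\infty$ and $q_{g_k}\to q_\infty$.

For real $Y$ we have $x(0,Y)=Y$ and $v'(0,Y)=0$. Hence, as functions of $Y\in\fp$, both $x(v,Y)-Y$ and $v'(v,Y)$ are $O(|v|)$ in $C^2$. It follows that
\begin{equation}\label{e: compare}
\Re\zeta=\xi_\infty+O(|v|+R|v|^2),\qquad q|_\fp=q_\infty+O(|v|+R|v|^2).
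\end{equation}
For $Y=itv$ with $t$ real we have $x=0$ and $v'=(1+t)v$. Thus $\Re\inp\zeta{iv}=2R|v|^2$, and so
$$
|\Im\zeta|\ge2R|v| .
$$
If $v=0$, then $\Re\zeta=\xi_\infty\neq0$. Hence $\zeta\ne0$ in all cases, and we have a peak.

By Corollary \ref{c: nilpotent}, $|\Im\zeta|=|\Re\zeta|$. The right-hand side is $O(1)$, by \eqref{e: v bound} and \eqref{e: compare}. Therefore $|v|=O(R^{-1})$, and the errors in \eqref{e: compare} are $O(R^{-1})$. By Proposition \ref{p: height}(b), the type $(\zeta,q)$ satisfies \eqref{e: concave} with $c/2$ in place of $c$ and with $\varepsilon=O(R^{-1})$. For large $R$ this contradicts Proposition \ref{p: no peak}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{t: main}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors. Assume that $\fg$ is not simple, or that it is $\mathfrak{sl}(3,\R)$ or $\mathfrak{sl}(3,\C)$. Then for every irreducible lattice $\Gamma\subset G$, every smooth, $K$-finite and $Z(\fg)$-finite function on $\Gamma\bs G$ has moderate growth.
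\end{thm}

\begin{proof}
We may assume that $\Gamma$ is not cocompact. Evaluating at a maximum point for $T$, we obtain from Proposition \ref{p: depth} that
$$
M(T-\delta/2)\ge M(T)/2,\qquad T\ge T_0 .
$$
Hence $M(T)=O(e^{NT})$ for some $N$. For large $h(g)$ it follows that
$$
|\bff(g)|\le M(h(g)+1)=O(e^{Nh(g)}).
$$
Since $h$ is Lipschitz on $G/K$, the right-hand side is bounded by a multiple of a power of $\|\Ad g\|$. Finally, $f$ is a component of $\bff$.
\end{proof}

\subsection{A dual formulation}

The following consequence describes a closed submodule by finitely many linear relations, in the manner of the Arthur--Campoli relations studied in \cite{BS}. We write $z\mapsto z^\vee$ for the principal anti-automorphism of $U(\fg)$.

\begin{cor}
Let $G$ and $\Gamma$ be as in Theorem \ref{t: main}. Let $\cI\subset Z(\fg)$ be a cofinite ideal and $\vartheta$ a finite set of $K$-types. Then the closure of $\cI\,C_c^\infty(\Gamma\bs G)_\vartheta$ has finite codimension in $C_c^\infty(\Gamma\bs G)_\vartheta$. It consists of the functions whose integral against every automorphic form annihilated by $\cI^\vee$ is zero.
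\end{cor}

\begin{proof}
The annihilator of this closure consists of the distributions of types $\vartheta^\vee$ which are annihilated by $\cI^\vee$. They are smooth by ellipticity, hence automorphic forms by Theorem \ref{t: main}. By \cite[Thm.~1]{HC} they form a finite dimensional space. Now apply the Hahn--Banach theorem.
\end{proof}

\section{The symplectic groups}\label{s: symplectic}

Let $\F$ be $\R$ or $\C$, let $n\ge2$, and let $G=\Sp(2n,\F)$ act on $\F^{2n}$ with symplectic basis $e_1,\dots,e_{2n}$. This is a simple Lie group of real rank $n$. We take $K=G\cap\mathrm U(2n)$.

Let $J$ be the stabilizer of the vector $e_1$. The transvections along $e_1$ form a central subgroup $Z\simeq\F$ of $J$. Let $a_t=\exp tH$ multiply $e_1$ by $e^t$ and $e_{n+1}$ by $e^{-t}$, and fix the other basis vectors. Every $g\in G$ can be written as $ja_tk$, with $j\in J$, $k\in K$ and
$$
t=t(g):=-\log\|g^{-1}e_1\| .
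$$

\subsection{Fourier--Jacobi coefficients}

\begin{lemma}\label{l: seed}
If $\F=\R$, let $\Gamma=\Sp(2n,\Z)$. If $\F=\C$, let $\Gamma$ be a suitable subgroup of finite index in the principal congruence subgroup of level $4$ of $\Sp(2n,\Z[i])$. There exist an eigenfunction $F\in\cA(\Gamma\bs G)$ of the Casimir element, transforming under $K$ by a character $\chi$, and a non-zero Fourier coefficient $F_\psi$ of $F$ along $Z$, such that $\varphi=F_\psi|_J$ has the following properties.
\begin{enumerate}
\item[(a)] $F_\psi(ja_t)=\varphi(j)\exp\big(\kappa t-\beta(e^{2t}-1)\big)$, with constants $\kappa,\beta>0$.
\item[(b)] The algebra $U(\fj)^{K\cap J}$ acts on $\varphi$ by scalars.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\F=\R$. Take a non-constant holomorphic Siegel modular form $\mathsf f$ of weight $\kappa$, and put $F(g)=(\mathsf f|_\kappa g)(iI_n)$. Write the matrix variable in blocks $\tau_{11},z,\tau'$. The Fourier--Jacobi expansion of $\mathsf f$ has a non-zero term
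$$
\mathsf f_m=\varphi_m(\tau',z)\,e^{2\pi im\tau_{11}},\qquad m>0 .
$$
Indeed, otherwise invariance under permutation matrices would show that every Fourier index of $\mathsf f$ has zero diagonal, and $\mathsf f$ would be constant. Put $F_\psi(g)=(\mathsf f_m|_\kappa g)(iI_n)$. The group $J$ preserves the space of holomorphic functions of the displayed shape. This gives (a), with $\beta=2\pi m$.

For $D\in U(\fj)$, the value $D\varphi(j)$ is obtained by applying to $\mathsf f_m|_\kappa j$ a fixed linear functional on holomorphic jets in $(\tau',z)$ at $(iI_{n-1},0)$. The center of $K\cap J\simeq\mathrm U(n-1)$ acts on the tangent space at this point with weights $2$ and $1$, which have the same sign. If $D$ is invariant, the functional has the same weight as evaluation, and so has order zero. This gives (b).

Let $\F=\C$. The real part of the symplectic form embeds $G$ in $\Sp(4n,\R)$, and $\Z[i]^{2n}$ is a self-dual lattice for it. As $G$ is simply connected, the oscillator representation gives a representation $\pi$ of $G$ in $\mathcal S(\C^n)$; see \cite{LV} for the facts used here. The Gaussian $v_0(x)=e^{-\pi|x|^2}$ transforms by a character of the connected semisimple group $K$, hence is $K$-fixed. The theta distribution $\Theta(v)=\sum_{x\in\Z[i]^n}v(x)$ transforms under the subgroup of level $4$ by a character of finite order. Let $\Gamma$ be its kernel, and put $F(g)=\Theta(\pi(g)v_0)$.

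The space of polynomials times $v_0$ is isomorphic to $S(\C^{2n})$ as a $K$-module. Since $K$ is transitive on spheres in $\C^{2n}$, the only invariants are the multiples of $v_0$. Hence $F$ is an eigenfunction of $Z(\fg)$.

An element $b\in Z\simeq\C$ acts as multiplication by $e^{\pi i\Re(bx_1^2)}$. As $\pi(g)v_0$ is even, the coefficient corresponding to $x_1^2=1$ is
$$
F_\psi(g)=2\sum_{x'\in\Z[i]^{n-1}}(\pi(g)v_0)(1,x'),
$$
which is positive at $g=e$. The map $v\mapsto v(1,\cdot)$ intertwines $\pi|_J$ with the Schr\"odinger--Weil representation of $J$ in $\mathcal S(\C^{n-1})$. Since $\pi(a_t)v(x)=e^tv(e^tx_1,x')$, we obtain (a) with $\kappa=1$ and $\beta=\pi$. Property (b) follows from the above description of the invariants, with $n-1$ in place of $n$.
\end{proof}

\subsection{The radial equation}

For a smooth function $u$ on $\R$ we put $\Phi_u(g)=F_\psi(g)\,u(t(g))$. This function is left $(\Gamma\cap J)$-invariant and has $K$-type $\chi$.

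\begin{lemma}\label{l: radial}
For every sufficiently large real $s$ there is an everywhere convergent series
$$
u_s(t)=\sum_{l\ge0}c_l\,e^{(s+2l)t},\qquad c_l>0,
$$
such that $\Phi_{u_s}$ is a joint eigenfunction of $U(\fg)^K$.
\end{lemma}

\begin{proof}
Let $D\in U(\fg)^K$. Modulo the left ideal generated by the elements $X-d\chi(X)$, $X\in\fk$, we may write $D$ as a finite sum $\sum D_{lm}H^m$. Here $D_{lm}\in U(\fj)$ has weight $l\ge0$ under $\ad H$. Averaging over $K\cap J$, which centralizes $H$, we may assume that each $D_{lm}$ is invariant. By Lemma \ref{l: seed}(b),
$$
D\Phi_u=\Phi_{D'u},
$$
where $D'$ is a differential operator on $\R$ whose coefficients are polynomials in $e^t$.

The function $t$ on $G/K$ has constant Laplacian, and its gradient at $ja_t$ is a fixed multiple of $H$. By Leibniz's rule and Lemma \ref{l: seed}(a), the operator attached to the Casimir element is therefore, up to a non-zero factor and an additive constant,
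$$
\Omega'=\partial_t^2+(a-4\beta e^{2t})\,\partial_t,\qquad\text{with }a\in\R .
$$
For a series of the stated shape, the equation $\Omega'u_s=s(s+a)u_s$ amounts to
$$
2l(2s+2l+a)\,c_l=4\beta(s+2l-2)\,c_{l-1},\qquad l\geq1.
$$
For large $s$ and $c_0=1$, this defines an everywhere convergent series with positive coefficients. Each $D'$ commutes with $\Omega'$. Thus $D'u_s$ solves the same equation, and it is $e^{st}$ times a power series in $e^t$. The other indicial root $-s-a$ is smaller than $s$, so $D'u_s$ is a multiple of $u_s$.
\end{proof}

\subsection{The Poincar\'e series}

\begin{thm}\label{t: counter}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] On $\Sp(2n,\Z)\bs\Sp(2n,\R)$ there is a real analytic joint eigenfunction of $Z(\fg)$ which transforms under $K$ by a character and does not have moderate growth.
\item[(b)] For a subgroup $\Gamma$ of finite index in $\Sp(2n,\Z[i])$, there is a $\Gamma$-invariant joint eigenfunction of all invariant differential operators on $\Sp(2n,\C)/K$ which does not have moderate growth.
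\end{enumerate}
\end{thm}

\begin{proof}
Let $\Gamma$ and $F$ be as in Lemma \ref{l: seed}, and recall that $\chi$ is trivial if $\F=\C$. Let $\Lambda$ be $\Z^{2n}$ or $\Z[i]^{2n}$. Put $\Phi=\Phi_{u_s}$ and
\begin{equation}\label{e: poincare}
f(g)=\sum_{\gamma\in(\Gamma\cap J)\bs\Gamma}\Phi(\gamma g).
\end{equation}
The map $\gamma\mapsto\gamma^{-1}e_1$ embeds the index set in $\Lambda\setminus\{0\}$.

Write $\gamma g=ja_tk$. The value $\varphi(j)$ is a weighted average of $F(zj)=F(gk^{-1}a_{-t}z)$, with $z$ in a fixed compact subset of $Z$. Hence $|\varphi(j)|\le C\|g\|^Ne^{N|t|}$, with $N$ independent of $s$. Fix $s>N+4n$, large enough for Lemma \ref{l: radial}. For every $t_0$, the terms of \eqref{e: poincare} with $t(\gamma g)\le t_0$ are then dominated by
\begin{equation}\label{e: tail}
C_{t_0}\|g\|^N\sum_{v\in\Lambda\setminus\{0\}}\|g^{-1}v\|^{N-s}\le C'_{t_0}\|g\|^{s}.
\end{equation}
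For $g$ in a compact set, all terms are of this kind for some $t_0$. Thus the series converges locally uniformly. Its sum is $\Gamma$-invariant, has $K$-type $\chi$, and is a joint eigendistribution of $U(\fg)^K$. By ellipticity it is real analytic.

Now fix $j\in J$ with $\varphi(j)\ne0$, and let $g=ja_t$ with $t\ge0$. For $v\in\Lambda\setminus\F e_1$, the distance from $j^{-1}v$ to $\F e_1$ has a positive lower bound, and $a_{-t}$ does not decrease this distance. The corresponding terms are therefore covered by \eqref{e: tail}, with $t_0$ independent of $t$.

It remains to consider the terms with $\gamma^{-1}e_1\in\F e_1$. If $\F=\C$, the only one is $\Phi(g)$, because of the congruence modulo $4$. If $\F=\R$, they are $\Phi(g)$ and $\Phi(-g)$, which are equal because $-1\in\Gamma$ is central. With $m=1$ or $m=2$, respectively, we find
$$
f(ja_t)=m\,\varphi(j)\,e^{\kappa t-\beta(e^{2t}-1)}u_s(t)+O(e^{st}).
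$$
The recursion in Lemma \ref{l: radial} shows that $lc_l/c_{l-1}\to2\beta$. Hence $c_l\ge c\,(3\beta/2)^l/l!$ for some $c>0$, and
$$
u_s(t)\ge c\,\exp\big(\tfrac32\beta e^{2t}\big),\qquad t\ge0 .
$$
For large $t$ it follows that $|f(ja_t)|$ is at least a positive multiple of $\exp(\frac12\beta e^{2t})$. Thus $f$ does not have moderate growth.
\end{proof}

\appendix
\section{A vanishing result}

Let $E$ be a Euclidean space, with inner product extended bilinearly to $E_\C$, and let $q$ be a real quadratic form on the real vector space underlying $E_\C$. We use the notation $Q^{[m]}$ of Section \ref{s: limits}.

\begin{lemma}\label{l: vanishing}
Let $w$ be holomorphic on $\{(s,y)\in\C\times E_\C\mid\Re s+q(y)<1\}$, with
$$
|w(s,y)|\le2\,(1-\Re s-q(y))^{-1}.
$$
Assume that $Q^{[m]}w=0$ for a non-zero polynomial $Q$ satisfying one of the following conditions.
\begin{enumerate}
\item[(a)] $Q$ factors through the orthogonal projection onto $F_\C$, where $F\subset E$ is a subspace on which $q$ is negative definite.
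\item[(b)] $Q=\inp\omega\cdot+b$, where $\inp\omega\omega=0$ and $q(\Re\omega)+q(\Im\omega)<0$.
\end{enumerate}
Then $w=0$.
\end{lemma}

\begin{proof}
Assume (a). For $\beta\in C_c^\infty(\R)$ we put $\tilde\beta(s)=\int\beta(\lambda)e^{-\lambda s}\,d\lambda$ and
$$
w_\beta(y)=\int_\R w(\sigma+it,y)\,\tilde\beta(\sigma+it)\,dt,\qquad\sigma\le-q(y).
$$
By Cauchy's theorem this is independent of $\sigma$, and it is entire in $y$. Moreover, $(\partial_sw)_\beta=w_{\lambda\beta}$ and
$$
|w_\beta(y)|\le C_\beta\sup\{e^{-\lambda\sigma}\mid\lambda\in\operatorname{supp}\beta\}.
$$
If $\beta$ is supported in $(-\infty,0)$, we let $\sigma\to-\infty$ and find $w_\beta=0$.

If $\beta$ is supported in $(0,\infty)$, we take $\sigma=-q(y)$. This shows that $w_\beta$ has Gaussian decay on $y_0+F$, for every $y_0\in E_\C$. Hence
$$
W(\beta,\nu)=\int_Fw_\beta(y_0+y)\,e^{-\inp\nu y}\,dy
$$
is entire in $\nu\in F_\C$. The differential equation gives
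$$
W\big(\lambda^mQ(\nu/\lambda)\beta,\ \nu\big)=0 .
$$
Given $\lambda_0>0$, there are an interval $I$ about $\lambda_0$ and a non-empty open set of $\nu$ such that $Q(\nu/\lambda)\ne0$ for $\lambda\in I$. For $\beta\in C_c^\infty(I)$, the function $W(\beta,\cdot)$ vanishes on this open set, hence everywhere. Thus $w_\beta=0$.

It follows that the Fourier transform of the bounded function $t\mapsto w(\sigma+it,y)$ is supported at zero. So $w$ is independent of $s$. Since $w\to0$ as $\Re s\to-\infty$, we conclude that $w=0$.

Assume (b). The vectors $\Re\omega$ and $\Im\omega$ are orthogonal, non-zero and of equal length. On the plane $F$ which they span, $q$ has negative trace. The trace-free part of $q|_F$ has the form $\Re(\mu\inp\omega y^2)$, with $\mu\in\C$. The function
$$
w'(s,y)=w(s-\mu\inp\omega y^2,\ y)
$$
satisfies the hypotheses for the form $q(y)-\Re(\mu\inp\omega y^2)$, which is negative definite on $F$. Since $\inp\omega\omega=0$, we still have $Q^{[m]}w'=0$. Hence case (a) applies.
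\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} A.~Andreotti and H.~Grauert, \emph{Algebraische K\"orper von automorphen Funktionen}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1961), 39--48.

\bibitem{BS} E.~P.~van den Ban and S.~Souaifi, \emph{A comparison of Paley--Wiener theorems for real reductive Lie groups}, J. Reine Angew. Math. \textbf{695} (2014), 99--149; arXiv:1111.3973.

\bibitem{Bo} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, Paris, 1969.

\bibitem{HC} Harish-Chandra, \emph{Automorphic forms on semisimple Lie groups}, Lecture Notes in Math., vol.~62, Springer, 1968.

\bibitem{Hi} M.~Hirano, \emph{Fourier--Jacobi type spherical functions for $P_J$-principal series representations of $\Sp(2,\R)$}, J. London Math. Soc. \textbf{65} (2002), 524--546.

\bibitem{Ho} L.~H\"ormander, \emph{Pseudo-differential operators and non-elliptic boundary problems}, Ann. of Math. \textbf{83} (1966), 129--209.

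\bibitem{Ko} M.~Koecher, \emph{Zur Theorie der Modulformen $n$-ten Grades. I}, Math. Z. \textbf{59} (1954), 399--416.

\bibitem{Le} E.~Leuzinger, \emph{An exhaustion of locally symmetric spaces by compact submanifolds with corners}, Invent. Math. \textbf{121} (1995), 389--410.

\bibitem{LV} G.~Lion and M.~Vergne, \emph{The Weil representation, Maslov index and theta series}, Progr. Math., vol.~6, Birkh\"auser, 1980.

\bibitem{Ma} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MW} R.~Miatello and N.~R.~Wallach, \emph{Automorphic forms constructed from Whittaker vectors}, J. Funct. Anal. \textbf{86} (1989), 411--487.

\bibitem{MT} S.~D.~Miller and T.~Trinh, \emph{On the nonexistence of automorphic eigenfunctions of exponential growth on $\SL(3,\Z)\bs\SL(3,\R)/\mathrm{SO}(3,\R)$}, Res. Number Theory \textbf{5} (2019).

\bibitem{Ni} D.~Niebur, \emph{A class of nonanalytic automorphic functions}, Nagoya Math. J. \textbf{52} (1973), 133--145.

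\bibitem{Pi} S.~Pinchuk, \emph{The scaling method and holomorphic mappings}, Proc. Sympos. Pure Math., vol.~52, Part~1, Amer. Math. Soc., 1991, pp.~151--161.

\bibitem{Wa} N.~R.~Wallach, \emph{Real reductive groups I}, Academic Press, 1988.

\end{thebibliography}
\end{document}
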